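# A quasipolynomial inverse theorem for the quantum uniformity norm $\mathsf Q^4$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the inverse problem for the fourth quantum uniformity norm on qubits. The expected answer, that a unitary of large norm correlates with a gate in the third level of the Clifford hierarchy, is false: there are $n$-qubit unitaries of norm at least $1/2$ for which all such correlations are $2^{-\Omega(\sqrt n)}$. The correct obstructions are isometries that intertwine Pauli operators with Clifford operators. For these we prove an inverse theorem with quasipolynomial bounds, together with its converse.

The inverse theorem comes from a structure theorem for maps into symplectic groups that respect many additive quadruples up to small rank. Its proof carries Milićević's approach to the classical uniformity norms over to noncommuting maps.

## §1 Introduction

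We start with the definition of the norms. Let $\mathcal H_n=(\mathbb C^2)^{\otimes n}$ and $G=\mathbb F_2^{2n}$, and let $(W_a)_{a\in G}$ be the Hermitian Pauli operators. For linear maps with domain $\mathcal H_n$, put $\langle A,B\rangle=2^{-n}\operatorname{tr}(A^\dagger B)$ and $\|A\|_2^2=\langle A,A\rangle$.

**Definition 1** (Bu, Gu and Jaffe [5]). For a unitary $U$ on $\mathcal H_n$, let $\partial_aU=W_aUW_aU^\dagger$. The *quantum uniformity norm* is given by
$$\|U\|_{\mathsf Q^k}^{2^k}=\mathbb E_{a_1,\dots,a_k\in G}\ \langle I,\partial_{a_1}\cdots\partial_{a_k}U\rangle .$$

On diagonal unitaries this is the Gowers norm $\mathsf U^k(\mathbb F_2^n)$. The role of polynomial phases is played by the *Clifford hierarchy* [9]. Its first level $\mathcal C_1$ consists of the Pauli operators times phases, and $U\in\mathcal C_{j+1}$ if $UW_aU^\dagger\in\mathcal C_j$ for all $a$. Thus $\mathcal C_2$ is the Clifford group. By [5], $\|U\|_{\mathsf Q^k}=1$ exactly when $U\in\mathcal C_{k-1}$.

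The inverse conjecture for these norms asserts that if $\|U\|_{\mathsf Q^k}\ge c$, then $|\langle U,R\rangle|\ge\Omega_{c,k}(1)$ for some $R\in\mathcal C_{k-1}$. It holds for $k\le3$. We show that it fails for $k=4$.

**Theorem 2.** *Let $m\geq 1$ and $n\ge m^2+4m$. There is a unitary $U$ on $\mathcal H_n$ with $\|U\|_{\mathsf Q^4}\ge1/2$ such that $|\langle U,R\rangle|\le4\cdot2^{-m/8}$ for all $R\in\mathcal C_3$.*

We then determine what the obstructions are.

**Definition 3.** An isometry $T:\mathcal H_n\to\mathcal H_{n+s}$ is a *third-level isometry* if for each $a\in G$ there is a Clifford operator $C_a$ on $\mathcal H_{n+s}$ with $TW_a=C_aT$.

For $s=0$ these are the elements of $\mathcal C_3$. In general they are the encodings of quantum codes whose logical Pauli operators can all be implemented by Clifford operators.

**Theorem 4** (Inverse theorem). *Let $U$ be a unitary on $\mathcal H_n$ with $\|U\|_{\mathsf Q^4}\ge c>0$. Then there are $s\le\log^{O(1)}(2/c)$ and a third-level isometry $T:\mathcal H_n\to\mathcal H_{n+s}$ such that*
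$$|\langle U\otimes|0^s\rangle,\,T\rangle|\ge\exp(-\log^{O(1)}(2/c)).$$
*Conversely, every third-level isometry $T:\mathcal H_n\to\mathcal H_{n+s}$ satisfies $\|U\|_{\mathsf Q^4}\ge2^{-s/2}|\langle U\otimes|0^s\rangle,T\rangle|$.*

Most of the work goes into a statement about matrices. Let $L$ be a group with a bi-invariant metric $d$, and let $\phi:A\to L$ be a map on a subset of an $\mathbb F_2$-vector space. We call a quadruple $(a,a+h,b,b+h)$ in $A$ *$r$-respected* if
$$d\big(\phi(a)^{-1}\phi(a+h),\ \phi(b)^{-1}\phi(b+h)\big)\le r .$$
Matrix groups carry the metric $d(S,S')=\operatorname{rank}(S-S')$.

**Theorem 5** (Structure theorem). *Let $G$ and $V$ be finite-dimensional $\mathbb F_2$-vector spaces, with $V$ symplectic, and let $r\ge1$. Let $A\subseteq G$, and suppose that $\phi:A\to\operatorname{Sp}(V)$ has at least $\delta|G|^3$ $r$-respected quadruples. Then there exist*

- *a number $s\le\log^{O(1)}(2/\delta)$ and a finite $2$-group $\Gamma$,*
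- *homomorphisms $\pi:\Gamma\to G$ and $\rho:\Gamma\to\operatorname{Sp}(V)$ with $|\ker\pi|\le2^s$,*
- *elements $x_0\in G$ and $u\in\operatorname{Sp}(V)$,*

*such that at least $2^{-s}|G|$ elements $a\in A$ admit $g\in\Gamma$ with $\pi(g)=a+x_0$ and $d(\phi(a),u\rho(g))\le sr$.*

We do not treat the norms $\mathsf Q^k$ for $k\ge5$, and we do not know whether Theorem 4 holds with polynomial bounds.

### 1.1. History of the problem

The classical inverse theorem over $\mathbb F_2^n$ is due in general to Tao and Ziegler [24]. There too the first guess at the obstructions was wrong for the fourth norm, as shown by Green and Tao [12] and by Lovett, Meshulam and Samorodnitsky [16]. Milićević obtained quasipolynomial bounds for $\mathsf U^4$ [17], and then for all norms in high characteristic [18]. Green and Peluse [11] have since obtained polynomial bounds for $\mathsf U^4$.

The quantum inverse problem was raised in [5]. Hinsche, Bao, van Dordrecht, Eisert, Briët and Helsen [13] solved it for $\mathsf Q^3$, with polynomial bounds. For $\mathsf Q^4$, Bao, Briët, Castro-Silva, van Dordrecht and Helsen [3] showed that unitaries of norm close to $1$ are close to $\mathcal C_3$, which gives a tester for the third level. We know of no earlier inverse theorem for $\mathsf Q^4$ with $c$ small.

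### 1.2. Comparison with the classical proof

The plan is taken from [17, 18]. One applies the preceding inverse theorem to derivatives, and studies the resulting system of linear maps, in which many quadruples are respected up to small rank. An abstract Balog–Szemerédi–Gowers argument shows that all short tuples are respected up to a short list of *error functions*. These are removed, and the system is completed to a subspace. Next comes a *change of category*: the maps are restricted to large subspaces on which the relations hold exactly. The restrictions are then reassembled by *weak gluing*.

Here the maps are composed rather than added, and the error functions can no longer be removed. They can be made central, and they then form the kernel of $\pi$ in Theorem 5. Theorem 2 shows that this is a real phenomenon.

### 1.3. Main tools

**Noncommutative sumset arguments.** We use metric versions of an argument of Tao on product sets [22], and of the sampling method of Croot and Sisask [7]. See also Sanders [20].

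**Barycentres of subspaces.** In place of the multilinear Bogolyubov argument of [18], we use Harder–Narasimhan filtrations of families of subspaces, as in [8, 1]. They serve the same purpose as the results on almost invariant subspaces in [25, 14, 19].

Together with gluing, barycentres let us correct approximate representations in the rank metric. This is analogous to the theorem of Gowers and Hatami [10]; see [15, 11] for additive versions and [2] for background. We need bounds independent of the order of the group, and we give a full proof.

## §2 Proof overview

**Preliminary step.** Many of the operators $UW_aU^\dagger$ correlate with Clifford operators. The symplectic matrices of these Clifford operators satisfy the hypothesis of Theorem 5.

**Phase 1** (§5). We complete this system to an approximate homomorphism on a small central extension $\Gamma$ of a subspace of $G$. This works for any target with a bi-invariant metric.

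**Phase 2** (§6). We change the category and glue. Each round halves the defect, so we end with a linear representation of $\Gamma$.

**Phase 3** (§7). We restore the symplectic form and the dimension.

**Final step** (§8). A second use of Phase 1, now for the discrete metric, deals with the Pauli parts of the Clifford operators. Averaging over the resulting group produces $T$.

Theorem 2 is proved in §4, independently of these phases.

## §3 Preliminaries

Logarithms are to base $2$, and all vector spaces are finite-dimensional.

### 3.1. Pauli and Clifford operators

For a unitary $U$, write $U_a=UW_aU^\dagger$. Since $\mathbb E_aW_aYW_a=\langle I,Y\rangle I$, we have
$$\mathbb E_a\langle U_a,R_a\rangle=|\langle U,R\rangle|^2\tag{1}$$
for unitaries $U,R$. The same identity and Parseval's identity give $\|U\|_{\mathsf Q^2}^4=\sum_y|\langle W_y,U\rangle|^4$. As $\partial_aU=W_aU_a$, it follows that
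$$\|U\|_{\mathsf Q^3}^8=\mathbb E_a\sum_y|\langle W_y,U_a\rangle|^4,\qquad \|U\|_{\mathsf Q^4}^{16}=\mathbb E_a\|U_a\|_{\mathsf Q^3}^8.\tag{2}$$
In particular, $\|U\otimes I\|_{\mathsf Q^3}=\|U\|_{\mathsf Q^3}\le1$.

A Clifford operator $C$ has a *symplectic part* $S_C\in\operatorname{Sp}(G)$, defined by $CW_aC^\dagger=\pm W_{S_Ca}$. The map $C\mapsto S_C$ is a surjective homomorphism with kernel $\mathcal C_1$. Keeping only $y=S_Ca$ in (2), and using (1) and convexity, gives
$$\|U\|_{\mathsf Q^3}\ge|\langle U,C\rangle|\qquad(C\in\mathcal C_2).\tag{3}$$

**Lemma 6.** *Let $C\in\mathcal C_2$ and $t=d(S_C,1)$. Then $C$ has exactly $2^t$ non-zero Pauli coefficients, each of modulus $2^{-t/2}$. In particular, $|\langle C,C'\rangle|\le2^{-d(S_C,S_{C'})/2}$ for all $C,C'\in\mathcal C_2$.*

*Proof.* Since $C=\pm W_{S_Cx}CW_x$, the moduli of the coefficients are constant on cosets of $\operatorname{im}(S_C-1)$. For $x\in\ker(S_C-1)$ we have $W_xCW_x=\pm C$. Hence the support lies in one coset of $\ker(S_C-1)^\perp=\operatorname{im}(S_C-1)$. Apply Parseval's identity. ∎

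We use the inverse theorem for $\mathsf Q^3$.

**Theorem 7** ([13]). *If $U$ is an $n$-qubit unitary with $\|U\|_{\mathsf Q^3}\ge c$, then $|\langle U,C\rangle|\ge(c/2)^{O(1)}$ for some $C\in\mathcal C_2$.*

### 3.2. Additive combinatorics

We need two published results.

**Theorem 8.**

**(i)** ([23, Corollary 6.20]) *A bipartite graph of density $\delta$, with classes of size $N$, has subsets of its two classes of size at least $(\delta/2)^{O(1)}N$ such that every pair of vertices, one from each subset, is joined by at least $(\delta/2)^{O(1)}N^2$ walks of length three.*

**(ii)** (Sanders [21]) *If $A\subseteq\mathbb F_2^N$ has density $\alpha$, then $A+A+A+A$ contains a subspace of codimension $O(\log^4(2/\alpha))$.*

### 3.3. Barycentres

For subspaces $X,Y$, write $[X:Y]=\dim X-\dim(X\cap Y)$. Let $K=(K_\gamma)$ be a finite family of subspaces of one space, and let $\lambda\in(0,1)$. Define $B_\lambda(K)$ to be a subspace of largest dimension among the maximizers of
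$$F(Y)=\mathbb E_\gamma\dim(Y\cap K_\gamma)-\lambda\dim Y .$$
For a constant family, this is the common member. Below, $\lambda$ is uniform on $(0,1)$.

**Lemma 9.** *The subspace $B_\lambda(K)$ is unique. If $K,K'$ are families with the same index set and $A$ is a linear map between their ambient spaces, then*
$$\mathbb E_\lambda[AB_\lambda(K):B_\lambda(K')]\le\mathbb E_\gamma[AK_\gamma:K'_\gamma].$$

*Proof.* Suppose first that $AK_\gamma\subseteq K'_\gamma$ for all $\gamma$. Put $B=B_\lambda(K)$, $B'=B_\lambda(K')$ and $B_0=B\cap A^{-1}B'$. The map $A$ identifies $B/B_0$ with $(AB+B')/B'$. It also embeds $(B\cap K_\gamma)/(B_0\cap K_\gamma)$ in $((AB+B')\cap K'_\gamma)/(B'\cap K'_\gamma)$. Writing $F'$ for the functional of $K'$, we get
$$F'(AB+B')-F'(B')\ge F(B)-F(B_0)\ge0.$$
Hence $AB\subseteq B'$. Taking $A=\mathrm{id}$ gives uniqueness.

As a function of $\lambda$, the maximum of $F$ is piecewise linear, with slope $-\dim B_\lambda(K)$ away from finitely many points. It equals $\mathbb E\dim K_\gamma$ at $0$ and vanishes at $1$. Therefore $\mathbb E_\lambda\dim B_\lambda(K)=\mathbb E_\gamma\dim K_\gamma$.

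In general, let $K''_\gamma=K_\gamma\cap A^{-1}K'_\gamma$. By the first paragraph, $B_\lambda(K'')$ lies in $B_\lambda(K)$ and is mapped into $B_\lambda(K')$. By the second, its average codimension in $B_\lambda(K)$ is $\mathbb E_\gamma[AK_\gamma:K'_\gamma]$. ∎

The last step is the familiar passage from monotonicity to $L^1$ contraction [6].

## §4 Failure of the inverse conjecture

*Proof of Theorem 2.* Use a control register $c=(x_1,x_2,y_1,y_2)\in(\mathbb F_2^m)^4$ and a target register indexed by $\mathbb F_2^{m\times m}$. Leave any remaining qubits idle. On the target, let $X^M|w\rangle=|w+M\rangle$ and $Z^M|w\rangle=(-1)^{\sum M_{ij}w_{ij}}|w\rangle$. Define
$$U=\sum_c|c\rangle\langle c|\otimes X^{p(c)}Z^{q(c)},\qquad p(c)=x_1y_1^{\mathsf T},\quad q(c)=x_2y_2^{\mathsf T}.$$

**Conjugates of Pauli operators.** Let $a=(\alpha_1,\alpha_2,\beta_1,\beta_2)$, and write $\Delta_af(c)=f(c+a)+f(c)$. Conjugating the shift $c\mapsto c+a$ by $U$ gives
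$$\sum_c(-1)^{\Delta_aq(c)\cdot p(c)}\,|c+a\rangle\langle c|\otimes X^{\Delta_ap(c)}Z^{\Delta_aq(c)}.$$
Here $\Delta_ap$ and $\Delta_aq$ are affine in $c$, and $\Delta_aq\cdot p=f_a+(\alpha_2\cdot x_1)(\beta_2\cdot y_1)$, where
$$f_a(c)=(\alpha_2\cdot x_1)(y_1\cdot y_2)+(\beta_2\cdot y_1)(x_1\cdot x_2).$$
A Pauli operator that does not shift $c$ is conjugated to itself times a quadratic phase in $c$. Consequently, if $W_b$ shifts $c$ by $a$, then
$$U_b=A_b\,(-1)^{f_a(c)},\tag{4}$$
where $A_b$ is a Clifford operator that shifts $c$ by $a$.

**The norm.** Averaging first over $x_2$ and $y_2$ gives
$$\langle A_b,U_b\rangle=\mathbb E_c(-1)^{f_a(c)}\ge\mathbb P(\alpha_2\cdot x_1=\beta_2\cdot y_1=0)\ge1/4.$$
By (2) and (3), $\|U\|_{\mathsf Q^4}\ge1/2$.

**Commutators.** Let $z_1=(-1)^{x_1\cdot x_2}$ and $z_2=(-1)^{y_1\cdot y_2}$. Their symplectic parts commute with each other and with every $S_{A_b}$. Since $U_bU_{b'}=\pm U_{b'}U_b$, equation (4) gives
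$$A_bA_{b'}=\pm A_{b'}A_b\,(-1)^{\Delta_{a'}f_a+\Delta_af_{a'}}.$$
Put $\theta(b,b')=\alpha_2\cdot\alpha_1'+\alpha_2'\cdot\alpha_1$, an alternating form of rank $2m$. The exponent above is the sum of $\theta(b,b')\,y_1\cdot y_2$, a multiple of $x_1\cdot x_2$, four products of two affine forms, and an affine form.

The symplectic part of a quadratic phase has distance from $1$ equal to the rank of the associated bilinear form. Hence
$$\theta(b,b')=1\ \Longrightarrow\ d(S_{A_b}S_{A_{b'}},S_{A_{b'}}S_{A_b})\ge2m-8.\tag{5}$$

**Correlations.** Let $R\in\mathcal C_3$ and $\delta=|\langle U,R\rangle|>0$. By (1), the set $\mathcal A$ of $b$ with $|\langle U_b,R_b\rangle|\ge\delta^2/2$ has density at least $\delta^2/2$.

Apply the identity $(-1)^{uv}=\frac12(1+(-1)^u+(-1)^v-(-1)^{u+v})$ to both terms of $f_a$. This writes $U_b$ as a combination of operators $A_bWz$, with $W$ Pauli and $z\in\{1,z_1,z_2,z_1z_2\}$. The absolute values of the coefficients sum to at most $4$. By Lemma 6, for each $b\in\mathcal A$ there is such a $z$ with
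$$d(S_{R_b},S_{A_b}S_z)\le t:=2\log(8/\delta^2).$$
The matrices $S_{R_b}$ commute. Thus the distance in (5) is at most $4t$ whenever $b,b'\in\mathcal A$.

It follows that either $4t\ge2m-8$, or $\mathcal A$ spans a $\theta$-isotropic subspace, in which case $\delta^2/2\le2^{-m}$. Both alternatives give $\delta\le4\cdot2^{-m/8}$. ∎

**Remark.** For this $U$, the obstruction in Theorem 4 may be taken to be
$$T|c,w\rangle=U|c,w\rangle\otimes|x_1\cdot x_2,\ y_1\cdot y_2\rangle.$$
The phase in (4) becomes quadratic when the two inner products are read from the new qubits, and a shift of $c$ changes those qubits affinely. So $T$ is a third-level isometry, and $\langle U\otimes|00\rangle,T\rangle\ge1/4$.

## §5 Completing a noncommutative system

Phase 1 is summarized by the following theorem.

**Theorem 10.** *Let $L$ be a group with a bi-invariant metric, let $G$ be an $\mathbb F_2$-vector space, and let $r>0$. Let $A\subseteq G$, and suppose that $\phi:A\to L$ has at least $\delta|G|^3$ $r$-respected quadruples. Then there are $s\le\log^{O(1)}(2/\delta)$, a finite $2$-group $\Gamma$, a homomorphism $\pi:\Gamma\to G$ with $|\ker\pi|\le2^s$, a map $\psi:\Gamma\to L$ with $\psi(1)=1$, and elements $x_0\in G$, $u\in L$ such that*

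**(i)** *$d(\psi(gh),\psi(g)\psi(h))\le sr$ for all $g,h\in\Gamma$;*

**(ii)** *at least $2^{-s}|G|$ elements $a\in A$ admit $g\in\Gamma$ with $\pi(g)=a+x_0$ and $d(\phi(a),u\psi(g))\le sr$.*

We work in the group $G\times L$. Its *fibres* are the sets $\{x\}\times L$. We use the metric of $L$ within each fibre, and put different fibres at infinite distance. A set is *$(K,t)$-thin* if its intersection with each fibre is covered by $K$ balls of radius $t$. This holds whenever no fibre contains more than $K$ points of the set at pairwise distances exceeding $t$.

### 5.1. The Balog–Szemerédi–Gowers step

**Lemma 11.** *There are $2\le K\le(2/\delta)^{O(1)}$ and a right translate $P$ of a subset of the graph of $\phi$, with $|P|\ge|G|/K$, such that the following holds. If $Q=P\cup P^{-1}\cup\{1\}$, then $Q^\ell$ is $(K^\ell,100\ell r)$-thin for every $\ell\ge1$.*

*Proof.* By averaging, choose $v(h)\in L$ for each $h\in G$ so that
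$$d(\phi(a)^{-1}\phi(a'),v(a+a'))\le r$$
holds for at least $\delta|G|^2$ ordered pairs $(a,a')$. These pairs form a bipartite graph. Apply Theorem 8(i) and concatenate walks. We obtain $A_0\subseteq A$ of density $(\delta/2)^{O(1)}$ in $G$, any two elements of which are joined by $(\delta/2)^{O(1)}|G|^5$ walks of length six.

A walk from $a$ to $a'$ with successive differences $h_1,\dots,h_6$ shows that $\phi(a)^{-1}\phi(a')$ is within $6r$ of $v(h_1)v(h_2)^{-1}\cdots v(h_5)v(h_6)^{-1}$. There are $|G|^5$ tuples with a given sum, and points more than $12r$ apart use disjoint sets of tuples. So, if $P_0$ is the graph of $\phi$ over $A_0$, then $P_0^{-1}P_0$ is $(K_0,12r)$-thin with $K_0\le(2/\delta)^{O(1)}$. Fix such a covering.

By the Cauchy–Schwarz inequality, at least $|P_0|^4/(K_0|G|)$ quadruples in $P_0$ satisfy $d(p^{-1}q,p'^{-1}q')\le24r$. Equivalently, $d(p'p^{-1},q'q^{-1})\le24r$. By averaging, we find $p_0\in P_0$, a number $\kappa\ge(\delta/2)^{O(1)}$ and a set $P\subseteq P_0p_0^{-1}$ of size at least $\kappa|G|$, with the following property. Each element of $Q$ is within $24r$ of $q'q^{-1}$ for at least $\kappa|G|$ pairs $(q,q')\in P_0^2$.

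Let $w\in Q^\ell$, and choose such a pair for each of its factors. Then $p_0^{-1}wp_0$ is within $24\ell r$ of
$$(p_0^{-1}q_1')(q_1^{-1}q_2')\cdots(q_\ell^{-1}p_0).$$
Replace each bracket by a centre from the covering. We get at least $(\kappa|G|)^\ell$ distinct tuples of centres whose product is within $48\ell r$ of $p_0^{-1}wp_0$. Only $K_0^{\ell+1}|G|^\ell$ tuples have their product in a given fibre. Hence $Q^\ell$ is $(K_0^{\ell+1}\kappa^{-\ell},96\ell r)$-thin. ∎

### 5.2. Shortening the list of errors

We now make the number of balls independent of the length of the product.

**Lemma 12.** *For each $m\ge1$ there is $P_1\subseteq P$, of size at least $K^{-O(m^3\log K)}|G|$, such that $(P_1^{-1}P_1)^m$ is $(K^4,O(m^2r))$-thin.*

*Proof.* Put $R=10^5m^2r$ and $\varepsilon=1/(10m)$, and define
$$\chi(y)=\max\big(0,\ 1-d(y,P^{-1}P)/R\big),\qquad f(y)=\mathbb E_{p\in P}\,\chi(p^{-1}y).$$
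For $\mathbf p\in P^k$, let $f_{\mathbf p}(y)=\mathbb E_{i\le k}\,\chi(p_i^{-1}y)$. All these functions are $R^{-1}$-Lipschitz, and $f=1$ on $P$.

Call a fibre *bad* for $\mathbf p$ if $|f_{\mathbf p}-f|>\varepsilon$ at some point of $Q^{2m+1}$ in it. In that case the discrepancy exceeds $\varepsilon/2$ at one of the $K^{2m+1}$ centres given by Lemma 11. By Hoeffding's inequality, a fixed fibre is bad with probability at most $2K^{2m+1}e^{-k\varepsilon^2/2}$. For suitable $k=O(m^3\log K)$, at least half of all $\mathbf p$ therefore have at most $|G|/(4mK)$ bad fibres. Call these samples *good*.

Cover $Q^2$ by $K^2|G|$ balls of radius $200r$. Classify the pairs $(t,\mathbf p)$, with $t\in P$ and $\mathbf p$ good, by the balls containing $tp_1,\dots,tp_k$. Some class contains at least $K^{-3k}|P|/2$ pairs. Within a class, $t$ determines $\mathbf p=\mathbf p(t)$, since $P$ meets each fibre at most once. Let $P_1$ be the set of $t$ occurring in this class. For $t,t'\in P_1$ and all $z$,
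$$|f_{\mathbf p(t)}(t^{-1}t'z)-f_{\mathbf p(t')}(z)|\le400r/R.$$

Take $w=w_1\cdots w_m$ with $w_j=t_j^{-1}t_j'$. For $p\in P$, let $z_j=w_{j+1}\cdots w_mp$. We may choose $p$ so that, for every $j$, the fibre of $z_j$ is not bad for $\mathbf p(t_j')$ and that of $z_{j-1}$ is not bad for $\mathbf p(t_j)$. Indeed, these conditions exclude at most $|G|/(2K)$ choices. Then
$$f(wp)\ge f(p)-m(2\varepsilon+400r/R)>0.$$
So $w$ is within $R$ of $Q^4$, and Lemma 11 finishes the proof. ∎

### 5.3. Making the errors central

*Proof of Theorem 10.* Let $k=\lfloor4\log K\rfloor$, and apply Lemma 12 with $m=6k+8$. Put $D=P_1^{-1}P_1$, so that $D^m$ is $(K^4,e)$-thin with $e=O(m^2r)$. Write $x\approx y$ if $d(x,y)\le r\log^{O(1)}(2K)$. Let $B$ be the part of $D^6$ in the fibre over $0$.

**Claim.** *Every $B'\subseteq B$ contains at most $k$ elements such that each $b\in B'$ is within $2e$ of a word of length at most $2k$ in these elements and their inverses.*

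Choose a longest sequence $b_1,\dots,b_j$ in $B'$, with $j\le k+1$, whose $2^j$ ordered subproducts are pairwise more than $2e$ apart. These subproducts lie in one fibre of $D^m$, so $j\le k$. Appending any $b\in B'$ destroys the separation. Thus $d(wb,w')\le2e$ for two subproducts $w,w'$, which proves the claim.

Apply the claim to $B$, obtaining elements $b_i$. Fix $t_0\in P_1$, and classify $t\in P_1$ by the balls containing the conjugates of the $b_i$ by $t_0^{-1}t$. This gives $P_2\subseteq P_1$, with $|P_2|\ge K^{-4k}|P_1|$, such that every element of $P_2^{-1}P_2$ commutes with every $b_i$ up to distance $2e$. Consequently,
$$xb\approx bx\qquad(x\in P_2^{-1}P_2,\ b\in B).\tag{6}$$

Fix $t_1\in P_2$. Since $G$ has exponent two, squares and commutators of elements of $t_1^{-1}P_2$ lie in $B$. Choose $P_3\subseteq t_1^{-1}P_2$, with $|P_3|\ge K^{-4}|P_2|$, whose squares all lie in one ball of radius $e$. Put $D_3=P_3^{-1}P_3\subseteq P_2^{-1}P_2$. Let $B_3\subseteq B$ be the part of $D_3^6$ over $0$.

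For $x,y\in P_3$, relation (6) gives $[x,y]^2\approx[x^2,y]\approx1$. Each $z\in B_3$ is a word of length $12$ in $P_3^{\pm1}$ with exponent sum zero. When we collect terms in $z^2$, the squares cancel approximately and boundedly many commutators remain. Hence $z^4\approx1$. Also, by (6), elements of $B_3$ approximately commute with each other and with $D_3^2$.

Apply the claim to $B_3$, obtaining $z_1,\dots,z_j$. Let $Z=(\mathbb Z/4)^j$ and $\zeta(\nu)=\prod_iz_i^{\nu_i}$, with $0\le\nu_i\le3$. Then $\zeta(\nu+\nu')\approx\zeta(\nu)\zeta(\nu')$. Each $\zeta(\nu)$ approximately commutes with $D_3^2$, and each element of $B_3$ is approximately some $\zeta(\nu)$.

By Theorem 8(ii), the projection of $D_3^2$ to $G$ contains a subspace $G'$ of codimension $\log^{O(1)}(2K)$. Choose $\sigma(x)\in D_3^2$ over each $x\in G'$, with $\sigma(0)=1$. There are $\nu(x,y)\in Z$, zero when $x=0$ or $y=0$, such that
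$$\sigma(x)\sigma(y)\approx\sigma(x+y)\zeta(\nu(x,y)).$$
By associativity, every element
$$\nu(x,y)+\nu(x+y,w)-\nu(y,w)-\nu(x,y+w)$$
has $\zeta$-image $\approx1$. Let $H\le Z$ be the subgroup generated by these elements. At most $2k$ of them suffice to generate it, so $\zeta(h)\approx1$ for all $h\in H$.

Modulo $H$, the function $\nu$ is a cocycle. It defines a central extension $\pi:\Gamma\to G'$ with kernel $Z/H$, of order at most $4^k$. Choose coset representatives $\mu$, using $0$ for $H$ itself. Let $\psi(x,\mu+H)$ be the $L$-component of $\sigma(x)\zeta(\mu)$. This gives (i).

Finally, at least $|P_3||G'|/|G|$ elements of $P_3$ lie over a single coset of $G'$. Fix one of them, $y_0$. For any such $y$ we have $y_0^{-1}y\in\sigma(x)B_3$ for some $x\in G'$, so $y_0^{-1}y\approx(\pi(g),\psi(g))$ for some $g$. The set $P_3$ is a two-sided translate of part of the graph of $\phi$. After conjugating $\psi$ by a fixed element of $L$, we obtain (ii). ∎

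## §6 Changing the category

Let $\Gamma$ be a finite group. An *$r$-representation* is a map $\phi:\Gamma\to\operatorname{End}(V)$ with $\phi(1)=\mathrm{id}$ and $\operatorname{rank}(\phi(gh)-\phi(g)\phi(h))\le r$ for all $g,h$.

We say that $\phi':\Gamma\to\operatorname{End}(V')$ is *$t$-close* to $\phi$ if there is a linear map $j:V\to V'$ such that $\dim\ker j$, $\dim\operatorname{coker}j$ and all the ranks of $\phi'(g)j-j\phi(g)$ are at most $t$. These parameters add under composition.

**Proposition 13.** *For every $r$-representation there is an $(r/2)$-representation that is $O(r)$-close to it. Consequently, there is a representation that is $O(r)$-close to it. The constants are absolute.*

The second statement follows by iterating the first, since ranks are integers. We prove the first in the rest of this section.

Write $N=\dim V$ and $\phi_{x,y}=\phi(x^{-1}y)$. A *section* over $(x_1,\dots,x_4)$ is a tuple $(v_1,\dots,v_4)\in V^4$ with $v_i=\phi_{x_i,x_j}v_j$ for all $i,j$. Any one entry determines the section. Expressing the entries in terms of $v_1$ leaves nine conditions, each of rank at most $r$. So the sections form a space of dimension at least $N-9r$.

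For pairs $a=(x_1,x_2)$ and $b=(x_3,x_4)$, let $L_{a,b}\subseteq V\oplus V$ consist of the pairs $(v_1,v_3)$ arising from sections. This is the graph of a partially defined isomorphism, with inverse $L_{b,a}$. It is unchanged when $a$ and $b$ are translated on the left by the same element. All averages below are over independent uniform variables.

### 6.1. Weak gluing

**Lemma 14.** *Let $0<\varepsilon<1$. There are a subspace $Y\le V$ of dimension $O(\varepsilon^{-3}r)$, with quotient map $q$, and linear maps $\pi_a:V\to V/Y$ for $a\in\Gamma^2$, such that*

**(i)** *$\operatorname{rank}(\pi_a-q\phi(x_1))\le r$ for $a=(x_1,x_2)$;*

**(ii)** *the map $(v,w)\mapsto\pi_av-\pi_bw$ on $L_{a,b}$ has average rank at most $8\varepsilon r$.*

*Proof.* Let
$$C_{x,y}=\operatorname{im}(\phi(x)\phi_{x,y}-\phi(y))+\operatorname{im}(\phi(y)\phi_{y,x}-\phi(x)),$$
a space of dimension at most $2r$.

Start with $Y_x=0$ for all $x$. As long as some $z$ allows us to decrease $\mathbb E[C_{x,y}:Y_x+Y_y]$ by more than $\varepsilon r$ by adding $C_{x,z}$ to every $Y_x$, do so. The process stops with $\dim Y_x\le4r/\varepsilon$. At that point, for every $z$,
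$$\mathbb E_{x,y}\,[C_{x,y}\cap(C_{x,z}+C_{y,z}):Y_x+Y_y]\le\varepsilon r,\tag{7}$$
because the left side is at most the decrease that $z$ would produce.

Next start with $Y=0$. As long as we can decrease $\mathbb E[Y_x:Y]$ by more than $\varepsilon r$ by adding to $Y$ a subspace of dimension at most $8r/\varepsilon$, do so. This stops with $\dim Y\le32r/\varepsilon^3$. Writing bars for images in $V/Y$, we then have
$$\mathbb E\dim\big(\bar Y_x\cap(\bar Y_y+\bar Y_z)\big)\le\varepsilon r.\tag{8}$$

Choose linear maps $\theta_{x,y}:V/Y\to\bar Y_x$ such that $w-\theta_{x,y}w\in\bar Y_y$ for $w\in\bar Y_x+\bar Y_y$. For $a=(x,y)$, define
$$\pi_a=q\phi(x)-\theta_{x,y}\,q\big(\phi(x)-\phi(y)\phi_{y,x}\big).$$
This satisfies (i).

For a section, put $t_i=\phi(x_i)v_i$. For distinct $i,j,l$, the difference $t_i-t_j$ lies in $C_{x_i,x_j}\cap(C_{x_i,x_l}+C_{x_j,x_l})$. By (7), on a subspace of sections of average codimension at most $6\varepsilon r$, we have $t_i-t_j\in Y_{x_i}+Y_{x_j}$ for all $i<j$. On that subspace,
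$$w_{ij}:=\bar t_i-\theta_{x_i,x_j}(\bar t_i-\bar t_j)\in(\bar t_i+\bar Y_{x_i})\cap(\bar t_j+\bar Y_{x_j}).$$
Comparing with $w_{23}$ and $w_{14}$ respectively, we get
$$w_{12}-w_{13}\in\bar Y_{x_1}\cap(\bar Y_{x_2}+\bar Y_{x_3}),\qquad w_{13}-w_{34}\in\bar Y_{x_3}\cap(\bar Y_{x_1}+\bar Y_{x_4}).$$
Since $\pi_av_1-\pi_bv_3=w_{12}-w_{34}$, property (ii) follows from (8). ∎

The maps $\pi_a$ are not translation invariant. However, for each $\gamma\in\Gamma$, the maps $\pi_{\gamma a}$ satisfy (ii) as well.

### 6.2. Covering by domains

For a family $X=(X_a)$ of subspaces of $V$, let $L^X_{a,b}=L_{a,b}\cap(X_a\oplus X_b)$. Let $D_{a,b}\subseteq X_a$ be its first projection.

**Lemma 15.** *There is a translation invariant family $X$ such that $\mathbb E\operatorname{codim}X_a\le18r$ and, for every $M\ge1$,*
$$\mathbb E\dim\Big(X_a\Big/\sum_{i\le M}D_{a,b_i}\Big)\le9r(3/4)^{M-1}.$$

*Proof.* Consider $\Psi(X)=\mathbb E\dim L^X_{a,b}-\frac12\mathbb E\dim X_a$. It satisfies $\Psi(X+X')+\Psi(X\cap X')\ge\Psi(X)+\Psi(X')$. So the sum $X$ of all maximizers is a maximizer, and it is translation invariant.

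Comparison with the constant family $V$ gives $\Psi(X)\ge N/2-9r$. Since $\dim L^X_{a,b}\le\dim X_a\le N$, this implies the codimension bound and the case $M=1$.

For any subspaces $Z_a\subseteq X_a$,
$$\dim L^X_{a,b}-\dim L^Z_{a,b}\le[D_{a,b}:Z_a]+[D_{b,a}:Z_b].$$
Maximality of $X$ therefore gives $\mathbb E[D_{a,b}:Z_a]\ge\frac14\mathbb E\dim(X_a/Z_a)$. Apply this with $Z_a=\sum_{i\le M}D_{a,b_i}$ for fixed $b_1,\dots,b_M$, and use induction on $M$. ∎

### 6.3. Halving the defect

*Proof of Proposition 13.* Let $M$ and $\varepsilon$ be constants to be chosen, and put
$$\eta=9M(3/4)^{M-1}r+8M^2\varepsilon r.$$
For $\mathbf a=(a_1,\dots,a_M)\in(\Gamma^2)^M$, let $V_{\mathbf a}=\bigoplus_iX_{a_i}$. Define $\pi^\gamma_{\mathbf a}:V_{\mathbf a}\to V/Y$ by $(v_i)\mapsto\sum_i\pi_{\gamma a_i}v_i$. All choices below are made on representatives of the orbits of tuples under left translation, and then extended invariantly.

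**Transition maps.** We define $\tau_{\mathbf{ab}}:V_{\mathbf b}\to V_{\mathbf a}$ on each summand $X_{b_l}$. For $w\in\sum_iD_{b_l,a_i}$, choose $(v_i,w_i)\in L^X_{a_i,b_l}$, depending linearly on $w$, with $\sum_iw_i=w$. Set $\tau_{\mathbf{ab}}w=(v_i)_i$, and extend by zero on a complement. Lemmas 14 and 15 give
$$\mathbb E\operatorname{rank}(\pi^\gamma_{\mathbf a}\tau_{\mathbf{ab}}-\pi^\gamma_{\mathbf b})\le\eta.\tag{9}$$

**Invariant quotients.** Let $I_{\mathbf a}=B_\lambda\big((\ker\pi^\gamma_{\mathbf a})_{\gamma\in\Gamma}\big)$. Translating $\mathbf a$ only permutes this family, so $I_{\mathbf a}$ is translation invariant. Let $q_{\mathbf a}:V_{\mathbf a}\to Q_{\mathbf a}=V_{\mathbf a}/I_{\mathbf a}$ be the quotient map. From now on, averages include $\lambda$.

Lemma 9 and (9) give $\mathbb E[\tau_{\mathbf{ab}}I_{\mathbf b}:I_{\mathbf a}]\le\eta$. Lemma 9, applied with a constant first family, also gives
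$$\mathbb E_\lambda\operatorname{rank}(q_{\mathbf a}A)\le\mathbb E_\gamma\operatorname{rank}(\pi_{\mathbf a}^\gamma A)\tag{10}$$
for any linear map $A$ into $V_{\mathbf a}$ that does not depend on $\lambda$ or $\gamma$.

Define $\bar\tau_{\mathbf{ab}}:Q_{\mathbf b}\to Q_{\mathbf a}$ by composing $q_{\mathbf a}\tau_{\mathbf{ab}}$ with a right inverse of $q_{\mathbf b}$. Then $\bar\tau_{\mathbf{ab}}q_{\mathbf b}-q_{\mathbf a}\tau_{\mathbf{ab}}$ has average rank at most $\eta$. By (9) and (10),
$$\mathbb E\operatorname{rank}(\bar\tau_{\mathbf{ab}}\bar\tau_{\mathbf{bc}}-\bar\tau_{\mathbf{ac}})\le4\eta,\qquad\mathbb E\operatorname{rank}(\bar\tau_{\mathbf{ab}}\bar\tau_{\mathbf{ba}}-\mathrm{id})\le3\eta.\tag{11}$$

**Comparison with $V$.** In this step, implied constants may depend on $M$ and $\varepsilon$. Let $x_i$ be the first entry of $a_i$, and put $x(\mathbf a)=x_1$. Let $\iota_{\mathbf a}:V\to V_{\mathbf a}$ be a projection onto $X_{a_1}$ followed by inclusion as the first summand. Put $j_{\mathbf a}=q_{\mathbf a}\iota_{\mathbf a}$.

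Define $\kappa:V_{\mathbf a}\to V$ by $\kappa((v_i))=\sum_i\phi_{x_1,x_i}v_i$. By Lemma 14(i),
$$\operatorname{rank}\big(\pi^\gamma_{\mathbf a}-q\phi(\gamma x_1)\kappa\big)\le2Mr.$$
The kernel of $q\phi(\gamma x_1)$ has dimension at most $\dim Y+r$. So $[\ker\pi^\gamma_{\mathbf a}:\ker\kappa]$ and $[\ker\kappa:\ker\pi^\gamma_{\mathbf a}]$ are both $O(r)$. By Lemma 9, the same holds on average with $I_{\mathbf a}$ in place of $\ker\pi^\gamma_{\mathbf a}$. Since $\kappa\iota_{\mathbf a}$ is a projection onto $X_{a_1}$, we deduce that
$$\mathbb E(\dim\ker j_{\mathbf a}+\dim\operatorname{coker}j_{\mathbf a})=O(r).\tag{12}$$

By (9) and Lemma 14(i), the map $\pi^\gamma_{\mathbf a}(\tau_{\mathbf{ab}}\iota_{\mathbf b}-\iota_{\mathbf a}\phi_{x(\mathbf a),x(\mathbf b)})$ has average rank $O(r)$. Thus (10) gives
$$\mathbb E\operatorname{rank}(\bar\tau_{\mathbf{ab}}j_{\mathbf b}-j_{\mathbf a}\phi_{x(\mathbf a),x(\mathbf b)})=O(r).\tag{13}$$

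**Self-correction.** We finish as in the linearity test of [4]. By Markov's inequality, fix $\lambda$ and $\mathbf a$ so that (11)–(13) remain true, up to an absolute factor, when any one of the variables is set equal to $\mathbf a$. By invariance, the same then holds for every $g\mathbf a$. We may therefore assume that $x(\mathbf a)=1$.

Put $A_g(\mathbf b)=\bar\tau_{\mathbf a,\mathbf b}\bar\tau_{\mathbf b,g\mathbf a}\in\operatorname{End}(Q_{\mathbf a})$. Comparing both $A_g(\mathbf b)$ and $A_g(\mathbf c)$ with $\bar\tau_{\mathbf a,\mathbf b}\bar\tau_{\mathbf b,\mathbf c}\bar\tau_{\mathbf c,g\mathbf a}$ shows that their difference has average rank $O(\eta)$. So for each $g$ we can choose $\psi(g)$ with
$$\mathbb E_{\mathbf b}\operatorname{rank}(\psi(g)-A_g(\mathbf b))=O(\eta).$$
By (11), we may take $\psi(1)=\mathrm{id}$. Invariance gives
$$A_g(g\mathbf b)A_h(\mathbf b)=\bar\tau_{\mathbf a,g\mathbf b}\,(\bar\tau_{\mathbf b,\mathbf a}\bar\tau_{\mathbf a,\mathbf b})\,\bar\tau_{g\mathbf b,gh\mathbf a},$$
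which differs from $A_{gh}(g\mathbf b)$ by average rank $O(\eta)$.

Hence $\psi$ is an $O(\eta)$-representation, with an absolute constant. Choose $M$ large and then $\varepsilon$ small, so that this defect is at most $r/2$. Two applications of (13) give $\operatorname{rank}(\psi(g)j_{\mathbf a}-j_{\mathbf a}\phi(g))=O(r)$ for every $g$. Together with (12), this proves the proposition. ∎

## §7 Restoring the symplectic form

**Proposition 16.** *Let $\Gamma$ be a finite $2$-group, let $(V,\omega)$ be a symplectic space over $\mathbb F_2$, and let $r\ge1$. For every $r$-representation $\phi:\Gamma\to\operatorname{Sp}(V)$ there is a homomorphism $\rho:\Gamma\to\operatorname{Sp}(V)$ with $d(\phi(g),\rho(g))=O(r)$ for all $g$.*

*Proof.* Proposition 13 gives a representation $\rho_0$ on a space $V'$, and a map $j:V\to V'$. Choose $p:V'\to V$ inverse to $j$ up to rank $O(r)$, and put $\omega'=p^*\omega$. The alternating forms $\rho_0(g)^*\omega'$ all differ from $\omega'$ by rank $O(r)$.

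Let $K_g\subseteq V'\oplus V'^*$ be the graph of $\rho_0(g)^*\omega'$. The group permutes these subspaces. Each is isotropic for the form
$$((v,f),(v',f'))\mapsto f(v')+f'(v).$$
By Lemma 9, there is $\lambda>1/2$ for which the invariant subspace $\Lambda=B_\lambda(K)$ satisfies $[\Lambda:K_1]+[K_1:\Lambda]=O(r)$.

Let $\Lambda_0$ be the radical of $\Lambda$. The image of $K_g\cap\Lambda$ in $\Lambda/\Lambda_0$ is isotropic, so it has at most half the dimension of that quotient. By maximality of $\Lambda$, its average dimension is at least $\lambda\dim(\Lambda/\Lambda_0)$. Hence $\Lambda=\Lambda_0$.

Let $V_1$ be the projection of $\Lambda$ to $V'$. The formula $b(v,v')=f(v')$, for $(v,f)\in\Lambda$, therefore defines an invariant symmetric form on $V_1$. It agrees with $\omega'$ on a subspace of codimension $O(r)$ in $V'$.

The map $v\mapsto b(v,v)$ is linear. Restrict to its kernel, and then take the quotient by the radical, which has dimension $O(r)$. We obtain a symplectic representation of dimension $\dim V+O(r)$.

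If this dimension is too small, add a trivial symplectic summand. If it is too large, repeatedly pass to $v^\perp/\langle v\rangle$ for a non-zero fixed vector $v$. Such a vector exists because $\Gamma$ is a $2$-group.

We now have a symplectic representation of dimension $\dim V$ that is $O(r)$-close to $\phi$. The comparison map is injective and preserves the forms on a subspace of $V$ of codimension $O(r)$. By Witt's theorem, this restriction extends to a symplectic isomorphism. Transport the representation to $V$ along it. ∎

*Proof of Theorem 5.* Apply Theorem 10 with $L=\operatorname{Sp}(V)$, and then apply Proposition 16 to $\psi$. ∎

## §8 Putting everything together

We need two more lemmas. Here $G=\mathbb F_2^{2n}$ again.

**Lemma 17.** *Let $A\subseteq G$ have density at least $\delta$. Suppose that unitaries $C_a$ satisfy $|\langle U_a,C_a\rangle|\ge\delta$ for $a\in A$. Then there are phases $\theta_{a,h}$ such that*
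$$Z_h=\mathbb E_a1_A(a)1_A(a+h)\,\theta_{a,h}\,C_a^\dagger C_{a+h}$$
*satisfies $\mathbb E_h|\langle U_h,Z_h\rangle|\ge\delta^4$. In particular, $\mathbb E_h\|Z_h\|_2^2\ge\delta^8$.*

*Proof.* Adjust the phases so that $\langle U_a,C_a\rangle\ge\delta$, and put $Y=\mathbb E_a1_A(a)C_aUW_a$. Then $\|Y\|_2\ge\langle U,Y\rangle\ge\delta^2$. Since $W_{a+h}W_a$ is a phase times $W_h$, expanding gives $\|Y\|_2^2=\mathbb E_h\langle U_h,Z_h\rangle$ for suitable $\theta_{a,h}$. ∎

**Lemma 18.** *Let a finite $2$-group $\Lambda$ act unitarily, and let $v$ be a unit vector with $\mathbb E_g|\langle v,gv\rangle|^2\ge\eta$. Then there are a subgroup $\Lambda_1$ of index at most $1/\eta$ and a homomorphism $\chi:\Lambda_1\to\mathbb C^\times$ such that $\langle v,\mathbb E_{g\in\Lambda_1}\overline{\chi(g)}\,gv\rangle\ge\eta$.*

*Proof.* Write $\langle v,gv\rangle=\sum_\sigma\operatorname{tr}(\sigma(g)M_\sigma)$, summing over irreducible representations. The $M_\sigma$ are positive semidefinite and their traces sum to $1$. Schur orthogonality gives $\eta\le\sum_\sigma(\operatorname{tr}M_\sigma)^2/\dim\sigma$. So some $\sigma$ has $1\ge\operatorname{tr}M_\sigma\ge\eta\dim\sigma$.

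Irreducible representations of $2$-groups are monomial. Thus $\sigma$ permutes the lines spanned by an orthonormal basis, and some basis vector $e$ has $\langle e,M_\sigma e\rangle\ge\eta$. Let $\Lambda_1$ be the stabilizer of its line, and let $\chi$ be the action on that line. The quantity in the statement is the squared norm of the projection of $v$ to the $\chi$-eigenspace, so it is at least $\langle e,M_\sigma e\rangle$. ∎

*Proof of Theorem 4.* Call a positive quantity *large* if it is at least $\exp(-\log^{O(1)}(2/c))$.

**Step 1: symplectic parts.** By (2) and Theorem 7, the hypothesis of Lemma 17 holds with $\delta\ge(c/2)^{O(1)}$ and Clifford operators $C_a$. Expanding $\|Z_h\|_2^2$, we find at least $\delta^8|G|^3/2$ quadruples in $A$ with
$$|\langle C_a^\dagger C_{a+h},C_b^\dagger C_{b+h}\rangle|\ge\delta^8/2.$$
By Lemma 6, these quadruples are $O(\log(2/c))$-respected by $a\mapsto S_{C_a}$.

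Apply Theorem 5. We obtain $\Gamma,\pi,\rho,u,x_0$ and a set $A'$ of large density. For $a\in A'$ we have $g_a\in\pi^{-1}(a+x_0)$ with
$$d(S_{C_a},u\rho(g_a))\le t\le\log^{O(1)}(2/c).$$
By Lemma 6, $C_a$ is a combination of Clifford operators with symplectic part exactly $u\rho(g_a)$, and the absolute values of the coefficients sum to at most $2^{t/2}$. One of these operators, $C'_a$, satisfies $|\langle U_a,C'_a\rangle|\ge2^{-t/2}\delta$.

**Step 2: Pauli parts.** Apply Lemma 17 to $(C'_a)_{a\in A'}$. For fixed $h$, the symplectic part of $C_a'^\dagger C'_{a+h}$ lies in $\rho(\pi^{-1}(h))$, so it takes at most $|\ker\pi|$ values. Two Clifford operators with the same symplectic part are proportional or orthogonal. Splitting $Z_h$ according to the symplectic part and using the Cauchy–Schwarz inequality, we get
$$\|Z_h\|_2^2\le|\ker\pi|\cdot\mathbb P_{a,b}\big(a,a+h,b,b+h\in A',\ \ C_a'^\dagger C'_{a+h}\propto C_b'^\dagger C'_{b+h}\big).$$
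Hence a large proportion of all quadruples are exactly respected in the group $L$ of Clifford operators modulo phases.

Give $L$ the discrete metric. Apply Theorem 10 with $r$ so small that the errors in its conclusion are less than $1$. Then $\psi$ is a homomorphism, and we denote the image of the resulting map $(\pi,\psi)$ by $\bar\Lambda\le G\times L$. This is a $2$-group for which $|G|/|\bar\Lambda|$ is large. Moreover, there is $A''\subseteq A'$ of large density such that
$$(a+b,[C_a'^\dagger C'_b])\in\bar\Lambda\qquad(a,b\in A'').$$

**Step 3: an intertwiner.** Let $\Lambda$ consist of the pairs $(i^jW_a,C)$ with $(a,[C])\in\bar\Lambda$ and $\det C=1$. This is a finite $2$-group. It acts unitarily on matrices by $(W,C)\cdot X=CXW^\dagger$.

Lemma 17, applied to $A''$, shows that $|\langle U_{a+b},C_a'^\dagger C'_b\rangle|$ is large on average over $a,b\in A''$. This quantity equals $|\langle U,g\cdot U\rangle|$ for any $g\in\Lambda$ above $(a+b,[C_a'^\dagger C_b'])$. For fixed $a$, distinct $b$ give distinct elements of $\bar\Lambda$. Therefore $\eta=\mathbb E_{g\in\Lambda}|\langle U,g\cdot U\rangle|^2$ is large.

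Apply Lemma 18, and put $X=\mathbb E_{g\in\Lambda_1}\overline{\chi(g)}\,g\cdot U$. Then $X$ has operator norm at most $1$, and $\langle U,X\rangle\ge\eta$.

Let $G'$ be the projection of $\Lambda_1$ to $G$. The projection of $\Lambda$ contains $A''+A''$, and $\Lambda_1$ has index at most $1/\eta$. So $G'$ has codimension $\log^{O(1)}(2/c)$. Since $g\cdot X=\chi(g)X$ on $\Lambda_1$, for each $a\in G'$ there is a Clifford operator $R$ with $XW_a=RX$.

**Step 4: an isometry.** A complement of the radical in $G'$ is a non-degenerate subspace of $G$, of codimension $2s\le2\operatorname{codim}G'$. Third-level isometries are preserved by right multiplication by Clifford operators. After multiplying $U$ and $X$ by such an operator, we may assume that this subspace consists of the Pauli operators on the first $n-s$ qubits.

For $y\in\mathbb F_2^s$, let $X_y=X(I\otimes|y\rangle)$. It intertwines each Pauli operator on $\mathcal H_{n-s}$ with a Clifford operator on $\mathcal H_n$. So $X_y^\dagger X_y$ commutes with all Pauli operators, and is a scalar at most $1$. For some $y$,
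$$\big|\operatorname{tr}\big((I\otimes\langle y|)U^\dagger X_y\big)\big|\ge2^{n-s}\eta.$$
Rescale this $X_y$ to an isometry $T_0$. Let $T=T_0\otimes W$, where $W$ is an $s$-qubit Pauli operator with $W|y\rangle=|0^s\rangle$. Then $T:\mathcal H_n\to\mathcal H_{n+s}$ is a third-level isometry, and $|\langle U\otimes|0^s\rangle,T\rangle|\ge2^{-s}\eta$, which is large.

**The converse.** Let $TW_a=C_aT$ for all $a$. Put $U'=U\otimes|0^s\rangle$ and $Y=\mathbb E_aC_aU'W_a$. Then $\langle T,Y\rangle=\langle T,U'\rangle$, so
$$|\langle U',T\rangle|^2\le\|Y\|_2^2\le\mathbb E_{a,b}\,2^{-n}\big|\operatorname{tr}\big((U_{a+b}\otimes|0^s\rangle\langle0^s|)\,C_a^\dagger C_b\big)\big|.$$
The projection $|0^s\rangle\langle0^s|$ is an average of Pauli operators. By (3) on $n+s$ qubits, followed by (2), the right side is at most
$$2^s\,\mathbb E_h\|U_h\|_{\mathsf Q^3}\le2^s\|U\|_{\mathsf Q^4}^2.\qquad∎$$
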